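\documentclass{article}
\usepackage[a4paper,textwidth=15cm,textheight=21.5cm,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Bry}{\operatorname{Bry}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
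\newcommand{\cyl}{\mathrm{cyl}}

\begin{document}
\title{Splitting and Curvature Decay for Steady Solitons\\ with Nonnegative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large-scale geometry of complete steady gradient Ricci solitons with bounded curvature and nonnegative Ricci curvature that are asymptotic to the bubble-sheet $\R^2\times\sph^{n-2}$, in every dimension $n\ge4$. Such a soliton is the product of a line with the Bryant soliton, or else its scalar curvature is $O(r^{-1}\log^2r)$ and its asymptotic cone is a ray. We assume no sign on the sectional curvature, no symmetry, and no critical point of the potential. The main step is a splitting theorem for ancient flows with nonnegative Ricci curvature and dominant linear mode. We also prove that on any steady soliton with nonnegative, nontrivial Ricci curvature, collapsed or not, the scalar curvature vanishes at infinity exactly when the asymptotic cone is a ray.
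\end{abstract}

\section{Introduction}

A triple $(M^n,g,f)$ with $\Ric+\nabla^2f=0$ is a \emph{steady gradient Ricci soliton}. If $g$ is complete and $\Phi_t$ is the flow of $\nabla f$, then $g(t)=\Phi_t^*g$ is an eternal Ricci flow, the \emph{canonical flow}. Noncollapsed steady solitons are the expected models for slowly forming singularities, and their geometry at infinity describes how a region of high curvature is attached to the rest of a flow.

In dimension three the only nonflat noncollapsed example is the Bryant soliton $\Bry^3$, by Brendle's theorem \cite{Bre13}. In each dimension $n\ge4$, Lai \cite{Lai24} found a family of noncollapsed examples with positive curvature operator and $\mathbb Z_2\times O(n-1)$-symmetry. Like $\R\times\Bry^{n-1}$, they are modeled at large scales on the \emph{bubble-sheet} $\R^2\times\sph^{n-2}$. Lai's collapsed three-dimensional flying wings open up to a sector, and their curvature stays positive along two edges. This suggests the following question.

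\begin{question}\label{q:main}
Can a steady soliton modeled on the bubble-sheet be a wing? That is, can its scalar curvature fail to vanish at infinity, if it does not split off a line?
\end{question}

Hebbar and \v{S}e\v{s}um \cite{HS26} studied this question for four-dimensional noncollapsed solitons with $\sec\ge0$, $\Ric>0$ and a critical point. They located two edges, proved linear decay away from them, and showed that the scalar curvature vanishes at infinity if and only if the asymptotic cone is a ray. In their setting the answer is now known to be negative. Han, Hebbar and \v{S}e\v{s}um \cite{HHS26} treated the symmetric case. Fang \cite{Fan26a,Fan26b} and Deng \cite{Den26} treated the general positively curved case and went on to classify the solitons, confirming the steady case of a conjecture of Haslhofer \cite{Has24}. In higher dimensions, Xiao \cite{Xia26} obtained curvature estimates under $O(n-1)$-symmetry. For the analogous theorem in mean curvature flow see \cite{CHH24}.

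These works rely on a sign for the sectional curvature or on symmetry. Without either, Bamler and Lai \cite{BL26} proved that an asymptotically cylindrical ancient flow deviates from the cylinder through a linear or a quadratic mode. In the linear case the flow is exponentially asymptotic to $\R^{k-1}\times\Bry^{n-k+1}$, and they proved that it equals this model if its curvature operator is nonnegative. For steady solitons with $k=1$, Chan and Lai \cite{CL26} removed the curvature condition.

Here we answer Question~\ref{q:main} in all dimensions under a sign condition on the Ricci curvature alone. Toponogov's theorem, Hamilton's matrix Harnack inequality and the maximum principle for the Lichnerowicz equation are then unavailable.

\subsection{Setting}

All manifolds are connected and complete. Let $g_\cyl$ be the time $-1$ metric of the round shrinking cylinder $\R^k\times\sph^m$, where $k\ge1$, $m\ge2$ and $n=k+m$.

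\begin{definition}[\cite{BL26}]
An ancient Ricci flow $(M^n,g(t))$ is \emph{asymptotically $(n,k)$-cylindrical} if, for some $p_0\in M$, the pointed manifolds $(M,|t|^{-1}g(t),p_0)$ converge smoothly to $(\R^k\times\sph^{n-k},g_\cyl)$ as $t\to-\infty$.
\end{definition}

\noindent\textbf{Assumptions.} For a steady soliton $(M^n,g,f)$ we consider the following conditions.
\begin{enumerate}[label=(\textbf{A\arabic*}),ref=A\arabic*]
\item\label{A1} $\Ric\ge0$, and $\Ric$ does not vanish identically.
\item\label{A2} The curvature is bounded.
\item\label{A3} The canonical flow is asymptotically $(n,2)$-cylindrical.
\end{enumerate}
Under \eqref{A1} we scale so that $R+|\nabla f|^2=1$. We fix $p_0\in M$, equal to the base point in \eqref{A3} when that condition is imposed, arrange $f(p_0)=0$, and put
\[
r=d(p_0,\cdot),\qquad \Sigma_s=\{f=-s\},\qquad D(s)=\diam_g\Sigma_s,\qquad \rho(s)=\sup_{\Sigma_s}R .
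\]
The diameter is measured in $M$. We call $f$ \emph{proper} if $f\to-\infty$ at infinity. We say that \emph{the asymptotic cone is a ray} if $(M,\lambda^{-2}g,p_0)\to([0,\infty),0)$ in the pointed Gromov--Hausdorff sense as $\lambda\to\infty$.

The solitons in the main results of \cite{HS26} satisfy \eqref{A1}--\eqref{A3}; see Sections 4 and 5 there.

\subsection{Main Results}

\begin{theorem}\label{thm:main}
Let $(M^n,g,f)$, $n\ge4$, satisfy \textup{\eqref{A1}--\eqref{A3}}. Then exactly one of the following holds.
\begin{enumerate}[(i)]
\item $(M,g)$ is isometric, up to scaling, to $\R\times\Bry^{n-1}$.
\item The potential is proper, the asymptotic cone is a ray, and for $r,s\ge2$,
\[
R\le C\,\frac{\log^2r}{r},\qquad D(s)\le C\sqrt s\,\log s .
\]
\end{enumerate}
In particular, \textup{(ii)} holds whenever $\Ric>0$.
\end{theorem}

The curvature bound is optimal up to one logarithm, since $\rho(s)\sim s^{-1}\log s$ on Lai's four-dimensional solitons \cite{HHS26,Fan26b,Den26}. The spherical cross-section matters: $\Bry^3\times\Bry^3$ has $\Ric>0$ and is modeled on $\R^2\times\sph^2\times\sph^2$, but its curvature does not decay.

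Alternative (i) comes from a rigidity theorem that holds for every $k$, and for ancient flows that need not be solitons. The term \emph{dominant linear mode} is recalled in Theorem~\ref{thm:BL}.

\begin{theorem}\label{thm:split}
Let $(M^n,g(t))_{t\le0}$ be an asymptotically $(n,k)$-cylindrical Ricci flow with bounded curvature, $\Ric\ge0$ and dominant linear mode. Then the flow splits isometrically as $\R^{k-1}\times M'$. If $n-k=2$, or if the flow is the canonical flow of a steady gradient soliton, then $M'$ is the Bryant soliton up to scaling.
\end{theorem}

Thus, for steady solitons in all dimensions and for ancient bubble-sheet flows in dimension four, nonnegative curvature operator can be replaced by $\Ric\ge0$ in \cite[Theorem~1.4]{BL26}, provided that the curvature is uniformly bounded.

Our last result extends the equivalence of \cite{HS26} to all dimensions and makes it quantitative. It needs no noncollapsing and no curvature bound.

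\begin{theorem}\label{thm:ray}
Let $(M^n,g,f)$ satisfy \textup{\eqref{A1}}. The following are equivalent:
\begin{enumerate}[(1)]
\item $R\to0$ at infinity;
\item $f/r\to-1$ at infinity;
\item the asymptotic cone is a ray.
\end{enumerate}
Moreover, if $f$ is proper, then for $s\ge2$,
\begin{equation}\label{eq:two}
\rho(s)\le C\Big(\frac{D(s)^2}{s^2}+\frac{\log s}{s}\Big),\qquad
D(s)\le C\log s+C\int_1^s\sqrt{\rho(\sigma)}\,d\sigma .
\end{equation}
\end{theorem}

\begin{corollary}
If \textup{\eqref{A1}} holds, $f$ is proper and $0<a<1$, then $\rho(s)=O(s^{-a})$ if and only if $D(s)=O(s^{1-a/2})$.
\end{corollary}

\begin{remark}
These results fall short of a full classification. One would like to show that the solitons in Theorem~\ref{thm:main}(ii) are Lai's, and to remove the hypothesis $\Ric\ge0$. We do neither, and we do not treat the quadratic mode when $k\ge3$.
\end{remark}

\subsection{Outline of the paper}

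Section~\ref{sec:prelim} states the results that we quote. The essential one is the asymptotic analysis of Bamler and Lai.

In Section~\ref{sec:width} we prove Theorem~\ref{thm:ray}. Concavity of $f$ makes $\sqrt{r^2-f^2}$ a $1$-Lipschitz function, which replaces Toponogov's theorem and gives the square in \eqref{eq:two}. The second inequality in \eqref{eq:two} is a quantitative form of the distance distortion argument of \cite{HS26}.

In Section~\ref{sec:quad} we treat the quadratic mode. We sweep out two hypersurfaces by the flow of $\nabla f$ and show that their normal geodesics focus within distance $C\sqrt s\log s$. In the $O(3)$-symmetric case, Fang \cite{Fan26b} obtains the same bound from concavity of the orbit radius, and our argument is a substitute for his that needs no orbits.

In Section~\ref{sec:lin} we prove the splitting. We compare a Euclidean coordinate $z$ of the neck, which is constant in time, with the solution $u$ of the heat equation that has the same asymptotics. Solutions of the heat equation serve as almost splitting functions in Bamler's work \cite{Bam20}; here we show that $u$ splits exactly. The Bochner formula gives $|\nabla u|\le1$, while $\Ric\ge0$ gives $|\p_z|\le1$. Hence $u-z$ is monotone along each $z$-line. It tends to zero at both ends, so equality holds throughout.

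Section~\ref{sec:proof} assembles the proofs. The appendix records two standard comparison estimates.

\section{Preliminaries}\label{sec:prelim}

Constants $c,C>0$ may change from line to line and may depend on the flow. We write $\Box=\p_t-\Delta_{g(t)}$.

Let $(M,g,f)$ satisfy \eqref{A1}. We use the standard identities
\begin{equation}\label{eq:id}
\nabla R=2\Ric(\nabla f),\qquad \Delta R-\langle\nabla f,\nabla R\rangle=-2|\Ric|^2,\qquad \Delta e^{-f}=e^{-f}.
\end{equation}
The strong maximum principle gives $0<R\le1$. Also $|\nabla f|\le1$ and $0\le\Ric\le Rg$. The function $f$ is concave along geodesics, so its critical points are global maxima and none lies in $\{f<0\}$. Along each orbit $t\mapsto\Phi_t(p)$, the function $R$ is nondecreasing and $|\nabla f|$ is nonincreasing.

The manifold $M$ has exactly one end. It is noncompact because compact steady solitons are Ricci-flat. If it had two ends, the Cheeger--Gromoll theorem would split it as a line times a compact steady soliton, and it would again be Ricci-flat.

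To state the results of Bamler and Lai, let $g'(t)$ be the canonical flow on $\R^{k-1}\times\Bry^{m+1}$, and let $y(\cdot,t)$ be the $g'(t)$-distance to $\R^{k-1}\times\{\text{tip}\}$.

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{BL26}}]\label{thm:BL}
Let $(M^n,g(t))_{t\le0}$ be an asymptotically $(n,k)$-cylindrical Ricci flow with bounded curvature. Then one of the following holds.
\begin{enumerate}[(a)]
\item The flow is a round shrinking cylinder.
\item \textup{(Dominant linear mode.)} The leading deviation from the cylinder is linear on $\R^k$. In this case, after a parabolic rescaling, there are $Y_0>0$ and diffeomorphisms onto their images $\psi_t:\{y(\cdot,t)>Y_0\}\to M$ such that $\psi_{t_1}$ extends $\psi_{t_2}$ for $t_1\le t_2$ and
\begin{equation}\label{eq:exp}
\big|\nabla^j\big(\psi_t^*g(t)-g'(t)\big)\big|_{g'(t)}\le C_je^{-c_jy}\qquad(j\ge0).
\end{equation}
\item \textup{(Dominant quadratic mode.)} Let $T\to\infty$ and $\eps=1/\log T$. There are charts by exhausting subsets of $\R^k\times\sph^m$ in which
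\begin{equation}\label{eq:quad}
T^{-1}g(-T)=g_\cyl+\big(\langle A_Tx,x\rangle+a_T\big)g_{\sph^m}+B_T+o(\eps)
\end{equation}
in $C^j$ on compact sets, for every $j$. Here $g_{\sph^m}$ is the spherical part of $g_\cyl$, $A_T$ is a symmetric matrix, $a_T\in\R$, $B_T$ is a constant symmetric tensor on $\R^k$, and
\[
\|A_T\|\ge c\eps,\qquad \|A_T\|+|a_T|+|B_T|\le C\eps .
\]
\end{enumerate}
\end{theorem}

The charts in (c) are those of the harmonic map heat flow gauge of \cite[Theorem~1.15]{BL26}, in which the base point $p_0$ stays at bounded distance from $\{0\}\times\sph^m$. We also need two uniqueness theorems for the Bryant soliton.

\begin{theorem}\label{thm:bryant}
\begin{enumerate}[(a)]
\item \textup{(Brendle \cite{Bre20}.)} A nonflat, noncompact, $\kappa$-noncollapsed ancient three-dimensional Ricci flow with bounded nonnegative sectional curvature is a shrinking cylinder, a quotient of one, or the Bryant soliton up to scaling.
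\item \textup{(Chan--Lai \cite{CL26}.)} A complete noncompact steady gradient soliton of dimension $d\ge4$ that is asymptotic to the round cylinder $\R\times\sph^{d-1}$ is the Bryant soliton up to scaling.
\end{enumerate}
\end{theorem}

We apply (b) only to a soliton that, outside a compact set, is exponentially close to the Bryant soliton with all derivatives.

\section{Scalar curvature and the width of level sets}\label{sec:width}

In this section we assume only \eqref{A1}. We first show that each level set contains a point at almost the least possible distance from $p_0$. Estimates of this kind go back to \cite{MS13,Wu13}.

\begin{lemma}\label{lem:center}
For every $s\ge2$ there is a point $q_s\in\Sigma_s$ with $s\le r(q_s)\le s+C\log s$.
\end{lemma}

\begin{proof}
Let $W(\lambda)=\int_{B(p_0,\lambda)}e^{-f}$. Test $\Delta e^{-f}=e^{-f}$ against the cutoff that is linear in $r$ between the values $1$ at $r=\lambda$ and $0$ at $r=\lambda+\delta$. As $|\nabla f|\le1$, this gives
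\[
W(\lambda)\le\delta^{-1}\big(W(\lambda+\delta)-W(\lambda)\big).
\]
Iterating and letting $\delta\to0$, we get $W(\lambda)\ge e^{\lambda-1}W(1)$ for $\lambda\ge1$. By Bishop's inequality, the closed ball of radius $\lambda$ therefore contains a point where $-f\ge\lambda-n\log\lambda-C$. Take $\lambda=s+C'\log s$ with $C'$ so large that the right side is at least $s$. A minimizing geodesic from $p_0$ to that point crosses $\Sigma_s$, and we let $q_s$ be a crossing point. The lower bound holds because $|f|\le r$.
\end{proof}

\begin{lemma}\label{lem:w}
On $\{f<0\}$ the function $w=\sqrt{r^2-f^2}$ is locally $1$-Lipschitz, and $R\le w^2/r^2$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a unit speed minimizing geodesic from $p_0$ to a point $p$ with $f(p)<0$. By concavity,
\begin{equation}\label{eq:slope}
\langle\nabla f(p),\gamma'\rangle\le \frac{f(p)}{r(p)}<0 .
\end{equation}
Hence $R=1-|\nabla f|^2\le1-f^2/r^2$. Wherever $r$ is differentiable, \eqref{eq:slope} also gives
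\[
\big|\tfrac12\nabla w^2\big|^2=r^2+f^2|\nabla f|^2+2r|f|\langle\nabla r,\nabla f\rangle\le r^2+f^2-2f^2=w^2 .
\]
So $\sqrt{w^2+\delta}$ is locally $1$-Lipschitz for every $\delta>0$, and we let $\delta\to0$.
\end{proof}

\begin{proposition}\label{prop:two}
If $f$ is proper, then $\rho$ is nonincreasing on $[1,\infty)$ and \eqref{eq:two} holds.
\end{proposition}

\begin{proof}
The flow of $-\nabla f/|\nabla f|^2$ carries $\Sigma_1$ diffeomorphically onto each $\Sigma_s$, $s\ge1$, and $R$ does not increase along it. So $\rho$ is nonincreasing, and $|\nabla f|\ge c$ on $\{f\le-1\}$.

The first inequality in \eqref{eq:two} is trivial if $D(s)\ge s$. Otherwise, a minimizing geodesic from $p\in\Sigma_s$ to $q_s$ stays in $\{f<0\}$. Lemmas~\ref{lem:center} and~\ref{lem:w} give
\[
w(p)\le w(q_s)+D(s)\le C\sqrt{s\log s}+D(s),
\]
and $R(p)\le w(p)^2/s^2$.

For the second inequality, let $L(s)$ be the distance between two points of $\Sigma_s$ that move by the above flow. Let $\gamma:[0,L]\to M$ be a minimizing geodesic joining them, and put $h=f\circ\gamma$. Since $h$ is concave and $h(0)=h(L)$, we have $h'(0)\ge0\ge h'(L)$. By the first variation formula, the upper right derivative of $L$ is at most
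\[
\frac{h'(0)}{|\nabla f|^2(\gamma(0))}-\frac{h'(L)}{|\nabla f|^2(\gamma(L))}
\le C\big(h'(0)-h'(L)\big)=C\int_\gamma\Ric(\gamma',\gamma').
\]
For $s\ge2$ we have $\Ric\le\rho(s/2)g$ within distance $s/2$ of $\Sigma_s$. Lemma~\ref{lem:second} with $\ell=\min\{s/2,\rho(s/2)^{-1/2}\}$ bounds the last integral by $C(\sqrt{\rho(s/2)}+1/s)$. Integrating from $2$ to $s$ proves the inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ray}]
(2)$\Rightarrow$(1) follows from Lemma~\ref{lem:w}.

(1)$\Rightarrow$(2). This implication is known in greater generality \cite{CDM22}; we give the short proof. The sets $K_\delta=\{R\ge\delta\}$, $\delta>0$, are compact. The forward orbit of a point $p$ stays in $K_{R(p)}$, where $f$ is bounded. Hence $\int_0^\infty|\nabla f|^2(\Phi_t(p))\,dt<\infty$, and the orbit enters $K_\delta$ for each $\delta<1$. Until it does, $f$ increases at rate at least $\sqrt{1-\delta}$ per unit length. Therefore
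\[
-f(p)\ge\sqrt{1-\delta}\;r(p)-C_\delta .
\]
Since $|f|\le r$, (2) follows.

(1)$\Rightarrow$(3). By (2), $f$ is proper, and \eqref{eq:two} gives $D(s)=o(s)$. If $p\in\Sigma_s$ and $p'\in\Sigma_{s'}$ with $1\le s\le s'$, then following the orbit of $p'$ up to $\Sigma_s$ shows that
\[
s'-s\le d(p,p')\le(1-\rho(s))^{-1/2}(s'-s)+D(s).
\]
The sets $\{f\ge-s\}$ are compact and $\rho(s)\to0$. So on bounded balls of $(M,\lambda^{-2}g,p_0)$, the map $\max\{-f,0\}/\lambda$ is a Gromov--Hausdorff approximation to $[0,\infty)$ whose error tends to zero.

(3)$\Rightarrow$(2). Let $r(p)=s\to\infty$. Since $r(q_s)/s\to1$, the points $p$ and $q_s$ have the same limit in the ray after rescaling by $s^{-1}$. Thus $d(p,q_s)=o(s)$, and $f(p)=-s+o(s)$.

The inequalities \eqref{eq:two} were proved in Proposition~\ref{prop:two}.
\end{proof}

\section{The quadratic mode}\label{sec:quad}

In this section we assume \eqref{A1}--\eqref{A3}, and that alternative (c) of Theorem~\ref{thm:BL} holds. Thus $k=2$ and $m=n-2$. Our goal is the following.

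\begin{proposition}\label{prop:quad}
The potential is proper. For all large $T$ there is a number $s_T=(1+o(1))T$ with $D(s_T)\le C\sqrt T\log T$.
\end{proposition}

We work on the soliton $(M,g(-T),f_T)$, where $f_T=f\circ\Phi_{-T}$. It is isomorphic to $(M,g,f)$ through $\Phi_{-T}$, and its gradient flow is again $\Phi_t$. Let $\Omega=\{|x|\le10\}\times\sph^m$ in the chart of \eqref{eq:quad}, and put
\[
\hat g_\sigma=T^{-1}g(-T+\sigma T),\qquad \hat g=\hat g_0 .
\]
By \eqref{A3}, the curvature of $\hat g_\sigma$ and its derivatives are bounded on arbitrarily large balls about $p_0$, uniformly for $|\sigma|\le\frac12$ and $T$ large. Lengths in such balls change by a bounded factor, so these bounds hold on $\Omega$. Hence
\begin{equation}\label{eq:time}
\|\hat g_\sigma-\hat g\|_{C^2(\Omega)}\le C|\sigma|,\qquad R_{g(t)}\le C/T\quad\text{on }\Omega\text{ for }|t+T|\le T/2 .
\end{equation}

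Choose $p_T\in\{0\}\times\sph^m$ and set
\[
s_T=-f_T(p_T),\qquad F=T^{-1/2}(f_T+s_T).
\]
We have $f_T(p_0)=-\int_{-T}^0\big(1-R_{g(t)}(p_0)\big)\,dt=-(1+o(1))T$, and $p_T$ lies within $g(-T)$-distance $C\sqrt T$ of $p_0$. So $s_T=(1+o(1))T$.

\begin{lemma}\label{lem:matrix}
After a rotation of $\R^2$ we have $F=x_1+O(\eps)$ in $C^2(\Omega)$, and the entries of $A_T$ satisfy
\[
A_{11}=o(\eps),\qquad A_{12}=o(\eps),\qquad A_{22}\le-c\eps .
\]
\end{lemma}

\begin{proof}
With respect to $\hat g$, the soliton identities read
\begin{equation}\label{eq:F}
|\nabla F|^2=1-T^{-1}R_{\hat g},\qquad \nabla^2F=-T^{-1/2}\Ric_{\hat g},\qquad \Ric_{\hat g}(\nabla F,\cdot)=\tfrac12T^{-1/2}\,dR_{\hat g}.
\end{equation}
Note that $T^{-1/2}=o(\eps)$. Since $\hat g=g_\cyl+O(\eps)$, the $g_\cyl$-Hessian of $F$ is $O(\eps)$. On each sphere $\{x\}\times\sph^m$ the restriction of $F$ has a critical point, so its gradient there is $O(\eps)$. It follows that $F$ is within $O(\eps)$ in $C^2$ of a linear function of $x$ with unit gradient. We rotate so that this function is $x_1$.

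Up to $o(\eps)$, the metric \eqref{eq:quad} is a warped product over a flat base, with warping function $(1+\langle A_Tx,x\rangle+a_T)^{1/2}$. So for $a,b\in\{1,2\}$,
\[
\Ric_{\hat g}(\p_a,\p_b)=-mA_{ab}+o(\eps),
\]
and the mixed components of $\Ric_{\hat g}$ are $o(\eps)$. The last identity in \eqref{eq:F} now gives $A_{1b}=o(\eps)$. From $\Ric\ge0$ we get $A_{22}\le o(\eps)$. Since $\|A_T\|\ge c\eps$, the lemma follows.
\end{proof}

Define two $m$-spheres, and the hypersurfaces that they sweep out, by
\[
S_\pm=\Omega\cap\{F=0,\ x_2=\pm1\},\qquad
\mathcal S_\pm=\{\Phi_t(q):q\in S_\pm,\ |t|\le T^{2/3}\}.
\]
The spheres lie in one level set of $f_T$, and by \eqref{eq:time} we have $|\nabla f_T|^2\ge\frac12$ on $\mathcal S_\pm$ with respect to $g(-T)$. Thus $\mathcal S_\pm$ are disjoint compact embedded hypersurfaces with boundary. Let $\nu$ be the unit normal of $\mathcal S_\pm$ that is close to $\pm\p_2$ along $S_\pm$. Our convention is that the mean curvature in the direction $\nu$ is $\tr\nabla\nu$.

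\begin{lemma}\label{lem:mean}
With respect to $\hat g$, the mean curvature of $\mathcal S_\pm$ in the direction $\nu$ is at most $-c\eps$ everywhere.
\end{lemma}

\begin{proof}
We first compute at a point of $S=S_\pm$. For a vector $\xi$ normal to $S$, let $h(\xi)=\tr_{TS}\nabla\xi$. This depends linearly on the value of $\xi$ at the point. By \eqref{eq:quad},
\[
\nabla^2x_2=(A_{21}x_1+A_{22}x_2)\,g_{\sph^m}+o(\eps),
\]
and $TS$ is $O(\eps)$-close to the tangent space of the spherical factor. Hence $h(\nabla x_2)=\pm mA_{22}+o(\eps)$. By \eqref{eq:F}, $h(\nabla F)=O(T^{-1/2})$. Since $\nu=\pm(1+O(\eps))\nabla x_2+O(\eps)\nabla F$, we obtain
\[
h(\nu)=mA_{22}+o(\eps).
\]
The remaining tangent direction of $\mathcal S_\pm$ is $N=\nabla F/|\nabla F|$. It contributes $-\langle\nu,\nabla_NN\rangle=O(T^{-1/2})$. This proves the bound along $S_\pm$.

Now let $q\in S_\pm$ and $|t|\le T^{2/3}$. The map $\Phi_t$ is an isometry from $\hat g_{t/T}$ to $\hat g$, and it maps the germ of $\mathcal S_\pm$ at $q$ to the germ at $\Phi_t(q)$. So the mean curvature at $\Phi_t(q)$ for $\hat g$ equals the mean curvature at $q$ for $\hat g_{t/T}$. By \eqref{eq:time}, this differs from the value computed above by $O(T^{-1/3})=o(\eps)$.
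\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quad}]
Distances are now measured with $g(-T)$. Let $\Sigma=\{f_T=-s_T\}$. We claim that for $p\in\Sigma$,
\begin{equation}\label{eq:gap}
d(p,S_+\cup S_-)\le T^{3/5}\quad\Longrightarrow\quad d(p,S_+\cup S_-)\le C\sqrt T\log T .
\end{equation}
Let $\Phi_t(q)$ be a point of $\mathcal S_+\cup\mathcal S_-$ closest to $p$, say with $q\in S_+$, and let $\ell\le T^{3/5}$ be its distance from $p$. Then
\[
|t|/2\le|f_T(\Phi_t(q))-f_T(p)|\le\ell .
\]
So $\Phi_t(q)$ is an interior point of $\mathcal S_+$. If $\ell>0$, a minimizing geodesic from it to $p$ starts in the direction $\nu$ or $-\nu$.

In the first case, Lemmas~\ref{lem:mean} and~\ref{lem:focal} give $\ell\le C\sqrt T/\eps=C\sqrt T\log T$.

In the second case, pull the geodesic back by $\Phi_t$. It becomes a $\hat g_{t/T}$-geodesic that starts at $q$ with direction $-\p_2+o(1)$. The hypersurface $\{\Phi_{t'}(S_-):|t'|\le2\sqrt T\}$ contains a graph $x_2=-1+o(1)$ over $\{|x_1|\le1\}\times\sph^m$, and the geodesic crosses this graph before $\hat g_{t/T}$-length $3$. Since $|t|+2\sqrt T<T^{2/3}$, the original geodesic meets $\mathcal S_-$ before length $3\sqrt T$. By minimality, $\ell\le3\sqrt T$.

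In either case $d(p,S_+\cup S_-)\le\ell+|t|\le3\ell$, and \eqref{eq:gap} follows.

The spheres $S_\pm$ lie in one component $\Sigma^0$ of $\Sigma$, and their union has diameter at most $C\sqrt T$. For large $T$, connectedness and \eqref{eq:gap} show that $\Sigma^0$ is compact with diameter at most $C\sqrt T\log T$.

It remains to show that $\Sigma=\Sigma^0$. Let $E=\bigcup_{t>0}\Phi_{-t}(\Sigma^0)$. On $E$ we have $|\nabla f_T|\ge\min_{\Sigma^0}|\nabla f_T|>0$. So $E$ is an unbounded open set with compact boundary $\Sigma^0$. As $M$ has one end, $M\setminus E$ is compact. It contains $\{f_T\ge-s_T\}$. The backward orbit of a point of $\Sigma\setminus\Sigma^0$ would be unbounded and disjoint from $E$, so there is no such point. Finally, $s_T\to\infty$, so $f$ is proper.
\end{proof}

\section{The linear mode}\label{sec:lin}

In this section $(M,g(t))_{t\le0}$ satisfies the hypotheses of Theorem~\ref{thm:split}. By Shi's estimates all derivatives of the curvature are bounded. We use $\psi_t$ to identify $\{y(\cdot,t)>Y_0\}$ with a subset of $M$. Let $z$ be one of the coordinates of $\R^{k-1}$. By the compatibility of the maps $\psi_t$, the function $z$ and the vector field $\p_z$ do not depend on time.

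On the Bryant soliton, away from the tip, $-\p_ty$ is bounded above and below by positive constants. At infinity the curvature is $O(1/y)$, while $\Delta y$, the mean curvature of the distance spheres, is comparable to $1/y$. In view of \eqref{eq:exp}, we may fix $Y>Y_0+2$ and $v>0$ such that on $\{y\ge Y-1\}$, with respect to $g(t)$,
\begin{equation}\label{eq:neck}
v\le-\p_ty\le C,\quad \Delta y>0,\quad \tfrac12\le|\nabla y|\le2,\quad |\nabla z|\le2,\quad |\Rm|\le C/y .
\end{equation}
We may also assume that $\{y=Y\}$ has mean curvature at least $h_0>0$ in the direction of $\nabla y$, for all $t$.

The map $\psi_t$ is proper on $\{y\ge Y-1\}$. Otherwise, a bounded subset of $M$ would contain infinitely many disjoint sets with a common positive lower volume bound, namely the images of small balls. Define the \emph{neck} and the \emph{core} by
\[
N_t=\{y(\cdot,t)>Y\},\qquad K_t=M\setminus N_t .
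\]
Then $\p K_t=\{y(\cdot,t)=Y\}$. The estimate \eqref{eq:exp} says nothing about the interior of $K_t$, and the next two lemmas supply what we need there.

\begin{lemma}\label{lem:core}
Every point of $K_t$ lies within distance $C$ of $\p K_t$. The function $z$ is $C$-Lipschitz on $\overline{N_t}$ for the distance $d_t$ of $(M,g(t))$. Here $C$ is independent of $t$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:focal}, since $\p K_t$ has mean curvature at most $-h_0$ in the direction pointing into $K_t$.

Let $p,q\in\overline{N_t}$ and $d=d_t(p,q)$. If $d\le\frac14$, a minimizing geodesic between them stays in $\{y>Y-1\}$, so $|z(p)-z(q)|\le2d$.

Suppose $d>\frac14$. At time $t-\tau$, both points have $y\ge Y+v\tau$. By \eqref{eq:neck}, $\Ric\le C(1+\tau)^{-1}g$ on the balls of radius $c\sqrt{1+\tau}$ about them. Lemma~\ref{lem:second} and the formula for the variation of distance give
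\[
d_{t-\tau}(p,q)\le d+C\sqrt\tau .
\]
Take $\tau=C_1d$, with $C_1$ so large that the right side is less than $v\tau/2$. The $g(t-\tau)$-distance from $p$ to $K_{t-\tau}$ is at least $v\tau/2$. So a minimizing geodesic from $p$ to $q$ at that time stays in the neck, and $|z(p)-z(q)|\le v\tau\le Cd$.
\end{proof}

By this lemma and volume comparison, unit balls in $(M,g(t))$ have volume bounded below. So the metrics $g(t)$ have uniformly bounded geometry. Let $P_{t,s}$, $s\le t$, be the propagator of the heat equation $\Box u=0$.

\begin{lemma}\label{lem:V}
For every sufficiently small $\theta>0$ there is a continuous function $V$ on $M\times(-\infty,0]$, with $V=e^{-\theta(y-Y)}$ on $N_t$ and $1\le V\le2$ on $K_t$, such that for some $c>0$,
\begin{equation}\label{eq:V}
P_{t,s}V(\cdot,s)\le e^{-c(t-s)}V(\cdot,t).
\end{equation}
\end{lemma}

\begin{proof}
On the neck, \eqref{eq:neck} gives
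\[
\Box V=\theta\big(-\p_ty+\Delta y-\theta|\nabla y|^2\big)V\ge\tfrac12\theta vV
\]
if $\theta\le v/8$.

On $K_t$ let $b=d_t(\cdot,\p K_t)$. This function is bounded, and $\Delta b\le0$ in the interior of $K_t$ by Lemma~\ref{lem:focal}. The Ricci curvature is bounded and $\p K_t$ moves with bounded speed, so $|\p_tb|\le C_2$. Put $A=C_2+1$ and
\[
V=1+\kappa(1-e^{-Ab})\quad\text{on }K_t,\qquad \kappa=\min\{1,\theta/(2A)\}.
\]
In the sense of distributions, $\Box V\ge\kappa Ae^{-Ab}(A-C_2)\ge cV$ in the interior of the core.

Along $\p K_t$, the derivative of $V$ in the unit direction of $\nabla y$ equals $-\kappa A$ from inside the core. From outside it equals $-\theta|\nabla y|\le-\theta/2\le-\kappa A$. So the corner contributes a nonnegative measure to $\Box V$. Hence $\Box V\ge cV$ on all of $M\times(-\infty,0]$ in the sense of distributions, and the comparison principle gives \eqref{eq:V}.
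\end{proof}

We fix $\theta$ as in the lemma, and smaller than the exponents $c_0,\dots,c_4$ in \eqref{eq:exp}.

\begin{lemma}\label{lem:u}
There is a smooth solution of $\Box u=0$ on $M\times(-\infty,0]$ with $|\nabla u|\le1$, such that for some $Y'>Y$,
\begin{equation}\label{eq:u}
|u-z|+|\nabla(u-z)|+|\nabla^2u|\le Ce^{-\theta y}\qquad\text{on }\{y\ge Y'\}.
\end{equation}
\end{lemma}

\begin{proof}
For each integer $j\le0$, use Lemma~\ref{lem:core} to extend $z$ from $\overline{N_j}$ to a $C$-Lipschitz function on $(M,g(j))$. Mollify the extension at a fixed scale and glue it back to $z$ with a cutoff in $y$. This gives a smooth function $X_j$ that equals $z$ on $\{y(\cdot,j)\ge Y+1\}$ and satisfies $|\nabla X_j|+|\nabla^2X_j|\le C$.

The functions $X_j$ and $X_{j-1}$ are Lipschitz and agree on a $C$-dense set, so $|X_j-X_{j-1}|\le C$. We patch them together with a partition of unity in time. The result is a smooth function $X$ with $|\nabla X|+|\p_tX|+|\Delta X|\le C$, which equals $z$ wherever $y$ exceeds a fixed constant. There, $\Box X=-\Delta z=O(e^{-\theta y})$ by \eqref{eq:exp}. Hence $|\Box X|\le CV$ everywhere.

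Define
\[
u(\cdot,t)=X(\cdot,t)-\int_{-\infty}^tP_{t,s}\big(\Box X(\cdot,s)\big)\,ds .
\]
By \eqref{eq:V}, the integral converges and $|u-X|\le CV$. Also $\Box u=0$. Interior parabolic estimates give \eqref{eq:u} and a global bound on $|\nabla u|$. In particular, $|\nabla u|^2-1\le CV$.

Along any Ricci flow,
\begin{equation}\label{eq:bochner}
\Box|\nabla u|^2=-2|\nabla^2u|^2 .
\end{equation}
The maximum principle for bounded subsolutions and \eqref{eq:V} therefore give
\[
|\nabla u|^2(\cdot,t)-1\le CP_{t,s}V(\cdot,s)\le Ce^{-c(t-s)} .
\]
Letting $s\to-\infty$ proves that $|\nabla u|\le1$.
\end{proof}

\begin{proposition}\label{prop:parallel}
We have $|\nabla u|\equiv1$ and $\nabla^2u\equiv0$. The function $u$ is independent of time and equals $z$ on the neck.
\end{proposition}

\begin{proof}
Fix a point $p$ with $y(p,0)>Y'+1$, and let $\gamma:\R\to M$ be the integral curve of $\p_z$ through $p$. At each time, $y$ is constant along $\gamma$, and $y(\gamma(\sigma),t)\ge Y'+v|t|$. Because $\Ric\ge0$, the length $|\gamma'(\sigma)|_{g(t)}$ is nonincreasing in $t$. By \eqref{eq:exp} it tends to $1$ as $t\to-\infty$. Thus
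\[
|\gamma'|_{g(0)}\le1 .
\]
Put $h(\sigma)=u(\gamma(\sigma),0)-z(\gamma(\sigma))$. This function is bounded by \eqref{eq:u}, and
\[
h'(\sigma)=du(\gamma'(\sigma))-1\le|\nabla u|(\gamma(\sigma),0)-1\le0 .
\]
So the limits $h(\pm\infty)$ exist, and
\begin{equation}\label{eq:int}
\int_\R\big(1-|\nabla u|(\gamma(\sigma),0)\big)\,d\sigma\le h(-\infty)-h(+\infty)<\infty .
\end{equation}

We claim that $h(\pm\infty)=0$. Since $z$ is independent of time, \eqref{eq:u} and the heat equation give
\begin{equation}\label{eq:h}
h(\sigma)=\int_{-\infty}^0\Delta u(\gamma(\sigma),t)\,dt,\qquad |\Delta u(\gamma(\sigma),t)|\le Ce^{-\theta v|t|}.
\end{equation}
By \eqref{eq:int}, there are $\sigma_i\to+\infty$ with $|\nabla u|(\gamma(\sigma_i),0)\to1$. Let $U=\{y(\cdot,0)>Y'+1\}$. This set is connected and invariant under translations in $z$.

Pull back $g(t)$ and $u-\sigma_i$ by the translation $z\mapsto z+\sigma_i$. By \eqref{eq:exp}, \eqref{eq:u} and interior estimates, a subsequence converges smoothly on $U\times(-\infty,0]$ to a Ricci flow and a solution $u_\infty$ of its heat equation. The function $1-|\nabla u_\infty|^2$ is a nonnegative supersolution by \eqref{eq:bochner}, and it vanishes at $(p,0)$. By the strong maximum principle it vanishes on $U\times(-\infty,0]$, and hence so does $\nabla^2u_\infty$.

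Therefore $\Delta u(\gamma(\sigma_i),t)\to0$ for each $t\le0$. Dominated convergence in \eqref{eq:h} gives $h(\sigma_i)\to0$, so $h(+\infty)=0$. The same argument applies at $-\infty$.

Now \eqref{eq:int} shows that $|\nabla u|(p,0)=1$. The strong maximum principle, applied this time on all of $M$, gives $|\nabla u|\equiv1$ for $t\le0$. Then $\nabla^2u\equiv0$ by \eqref{eq:bochner}, and $\p_tu=\Delta u=0$. Letting $t\to-\infty$ in \eqref{eq:u} shows that $u=z$ on the neck.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Apply Proposition~\ref{prop:parallel} to each coordinate of $\R^{k-1}$. We obtain time-independent functions $u_1,\dots,u_{k-1}$ with parallel gradients. These gradients are orthonormal, because their inner products are constant in space and tend to $\delta_{ij}$ as $y\to\infty$. They are independent of time, because $\p_t\nabla u_i=2\Ric(\nabla u_i)=0$. Hence the flow is the product of $\R^{k-1}$ with a flow on
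\[
M'=\{u_1=\dots=u_{k-1}=0\}.
\]

The functions $u_i$ agree with the Euclidean coordinates on the neck. So $\psi_t$ restricts to an embedding of the exterior of a ball in $\Bry^{m+1}$ into $M'$, and \eqref{eq:exp} holds for this embedding. By Lemma~\ref{lem:core}, the complement of its image has uniformly bounded diameter.

Suppose $m=2$. Then $M'$ is a complete three-dimensional ancient flow, so its sectional curvature is nonnegative \cite{Che09}. It is $\kappa$-noncollapsed, since it has uniformly bounded geometry and is close to the Bryant soliton outside a set of uniformly bounded diameter. Its curvature tends to zero at infinity, so it is not a quotient of the cylinder. Theorem~\ref{thm:bryant}(a) shows that it is the Bryant soliton.

Suppose that $m\ge3$ and that the flow is the canonical flow of $(M,g,f)$. The factor $M'$ is totally geodesic and has the same Ricci tensor, so the restriction of $f$ makes it a steady gradient soliton. Theorem~\ref{thm:bryant}(b) applies.
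\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:BL} to the canonical flow. The scalar curvature is not constant in space, by \eqref{eq:id}, so the flow is not a round cylinder. If the linear mode dominates, Theorem~\ref{thm:split} gives (i).

Suppose that the quadratic mode dominates. By Proposition~\ref{prop:quad}, $f$ is proper. Given a large $s$, take $T=s/2$, so that $s/3\le s_T\le s$. Propositions~\ref{prop:two} and~\ref{prop:quad} give
\[
\rho(s)\le\rho(s_T)\le C\Big(\frac{D(s_T)^2}{s_T^2}+\frac{\log s_T}{s_T}\Big)\le C\,\frac{\log^2s}{s}.
\]
In particular, $R\to0$ at infinity. By Theorem~\ref{thm:ray}, the asymptotic cone is a ray and $f/r\to-1$, so $R\le Cr^{-1}\log^2r$. The second inequality in \eqref{eq:two} then gives $D(s)\le C\sqrt s\log s$. This proves (ii).

On $\R\times\Bry^{n-1}$ the scalar curvature does not decay and the Ricci tensor has a kernel. So the alternatives exclude each other, and $\Ric>0$ forces (ii).
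\end{proof}

\appendix
\section{Two comparison estimates}

The first estimate is the one behind Perelman's distance distortion bound \cite[Lemma~8.3]{Per02}.

\begin{lemma}\label{lem:second}
Let $\gamma:[0,L]\to M^n$ be a unit speed minimizing geodesic, and let $\ell>0$, $K\ge0$. If $\Ric\le Kg$ at the points of $\gamma$ within distance $\ell$ of its endpoints, then
\[
\int_\gamma\Ric(\gamma',\gamma')\le\frac{2(n-1)}{\ell}+2K\ell .
\]
\end{lemma}

\begin{proof}
This is clear if $L\le2\ell$. Otherwise let $\varphi(\sigma)=\min\{1,\sigma/\ell,(L-\sigma)/\ell\}$. The second variation formula gives
\[
\int\varphi^2\Ric(\gamma',\gamma')\le(n-1)\int(\varphi')^2=\frac{2(n-1)}{\ell},
\]
and $\int(1-\varphi^2)\Ric(\gamma',\gamma')\le2K\ell$.
\end{proof}

The second is the classical focal point estimate; see for instance \cite{Kas83}.

\begin{lemma}\label{lem:focal}
Let $\Ric\ge0$, and let $\gamma:[0,L]\to M^n$ be a unit speed geodesic from an interior point of a hypersurface $\mathcal S$ that realizes the distance from $\gamma(L)$ to $\mathcal S$. Suppose that the mean curvature of $\mathcal S$ in the direction $\gamma'(0)$ is at most $-h<0$. Then $L\le(n-1)/h$, and $\Delta d(\cdot,\mathcal S)\le0$ at $\gamma(L)$ in the barrier sense.
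\end{lemma}

\begin{proof}
There is no focal point on $[0,L)$, and there the mean curvature $H$ of the parallel hypersurfaces satisfies $H'\le-H^2/(n-1)$ with $H(0)\le-h$. So $H$ stays negative, and it would reach $-\infty$ no later than at distance $(n-1)/h$. The barrier statement follows by Calabi's trick. Where it holds on an open set, it also holds in the sense of distributions.
\end{proof}

\end{document}
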